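\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Free}{\mathcal{F}_{n,m}(K_{r+1})}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Pen}{\operatorname{Pen}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The emergence of color classes in sparse $K_{r+1}$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A typical $K_{r+1}$-free graph with $n$ vertices and $m$ edges is quasirandom when $n\ll m\ll n^{2-2/(r+2)}$ and nearly $r$-partite when $m\gg n^{2-2/(r+2)}$. We describe how the first structure turns into the second when $r$ is large. As $m/n^{2-2/(r+2)}$ grows, almost independent sets of $\Theta(n/r)$ vertices separate from a quasirandom bulk one at a time, until there are $(0.0887\ldots+o(1))r$ of them. The graph then jumps to a nearly $r$-partite structure. Each step is a first-order phase transition in the number of $K_{r+1}$-free graphs. Apart from a bounded number of initial steps, we locate these transitions asymptotically and determine the typical structure between them.
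\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

Write $\Free$ for the set of $K_{r+1}$-free graphs on $[n]$ with $m$ edges. Almost all $K_{r+1}$-free graphs are $r$-partite~\cite{EKR,KPR}, whereas forbidding a clique has no visible effect on a very sparse random graph. Pr\"omel and Steger~\cite{PS} began the study of how a typical member of $\Free$ changes with $m$. Extending work of Osthus, Pr\"omel, and Taraz~\cite{OPT} on triangles, Balogh, Morris, Samotij, and Warnke~\cite{BMSW} found the sharp threshold above which it is exactly $r$-partite. This threshold exceeds $n^{2-2/(r+2)}$ by a power of $\log n$.

The color classes, however, form earlier. If $m\gg n^{2-2/(r+2)}$, then a typical graph is already $r$-partite up to $o(m)$ edges~\cite{BMS,Lu,ST}, and if $n\ll m\ll n^{2-2/(r+2)}$, then it is quasirandom. All the large-scale structure is therefore created in the \emph{critical window} $m=\Theta(n^{2-2/(r+2)})$, and it remains to understand how. Jenssen, Perkins, and Potukuchi~\cite{JPP} conjectured that for triangles this happens at a single order--disorder transition, and proposed the analogous problem for larger cliques. We show that for large $r$ the picture is quite different: the window contains a cascade of phase transitions whose length is linear in $r$.

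\subsection{Main result}

Throughout, $k=r+1$ and $N=\binom k2$. For a constant $b>0$, let
\[
m=(b+o(1))\,n^{2-\frac{2}{r+2}},\qquad p=m\Big/\binom n2,\qquad \beta=\frac{2(2b)^{N-1}}{k!}.
\]
Thus a random graph with $m$ edges contains about $\beta m$ copies of $K_k$. By a theorem of Kwan and Pham~\cite{KP}, recalled below, there is a function $f$, depending on $r$, such that
\begin{equation}\label{eq:count}
|\Free|=\binom{\binom n2}{m}\exp\big(-(f(\beta)+o(1))m\big).
\end{equation}

A \emph{kernel} is a symmetric measurable function $W\colon[0,1]^2\to[0,\infty)$ with $\int W=1$. Let $W_G$ be the adjacency matrix of $G$ divided by $p$, viewed as a step function. We call $G$ \emph{$\eps$-close} to $W$ if the cut distance $\delta_\square(W_G,W)$ is at most $\eps$, see~\cite{Lov}. Informally, the edges of $G$ are then distributed, up to an error $O(\eps m)$, as in the random graph with edge probabilities $pW$.

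A \emph{$j$-class kernel} is given by $j$ disjoint \emph{classes} of equal measure, with union $A$, and the \emph{remainder} $R=[0,1]\setminus A$. It vanishes inside each class, and it is constant on the rest of $A\times A$, on $A\times R$, and on $R\times R$. The \emph{Tur\'an kernel} $T_r$ is the one with $r$ classes and no remainder.

For $0\le s\le 1/4$, define $\lambda,q,\eta,L,\gamma$ as functions of $s$ by
\[
\lambda=\frac{3}{1+2s},\qquad q=1+\frac{4s(1-s)}{3},\qquad \eta=\sqrt{\frac{\lambda^3}{4q}},
\]
\[
L=\frac{\eta(q^2-1)}{2},\qquad \gamma=s\lambda^2+\frac{\eta^2(q^2-1)}{2}.
\]
Both $L$ and $\gamma$ are increasing. Let $s_*=0.0887\ldots$ solve $\gamma(s_*)=1$; then $L(s_*)=0.219\ldots$.

\begin{thm}\label{thm:main}
There are absolute constants $j_0$ and $r_0$ such that for every $r\ge r_0$ there exist an integer $J=(s_*+o(1))r$ and numbers $\beta_{j_0}<\dots<\beta_J<\beta_{J+1}$, with
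\[
\log\beta_j=(1+o(1))\,L(j/r)\,r^{3/2},
\]
for which the following hold.
\begin{enumerate}[(i)]
\item If $\beta\le k^{-4}$, then almost every graph in $\Free$ is $o(1)$-close to the constant kernel as $n\to\infty$.
\item If $\beta_j<\beta<\beta_{j+1}$ with $j_0\le j\le J$, then almost every graph in $\Free$ is $r^{-100}$-close to a $j$-class kernel $B_j=B_j(\beta)$. Its classes have measure $(1+o(1))\lambda(j/r)/r$, and its nonzero values are $1+O(r^{-1/2})$.
\item If $\beta>\beta_{J+1}$, then almost every graph in $\Free$ is $r^{-100}$-close to $T_r$.
\item The function $f$ is not differentiable at any of $\beta_{j_0},\dots,\beta_{J+1}$.
\end{enumerate}
Except in (i), the terms $o(1)$ tend to zero as $j$ and $r$ tend to infinity.
\end{thm}

The kernels $B_j$ are defined in Section~\ref{sec:block}. Each is far from $r$-partite, since its remainder has measure more than $3/4$. Hence $\beta_{J+1}$ is a sharp threshold at which the number of edges that must be deleted to make the graph $r$-partite drops from more than $m/(2r)$ to $O(r^{-99}m)$.

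In terms of $m$, the cascade has relative width $(2L(s_*)+o(1))r^{-1/2}$. The theorem leaves out the range $k^{-4}<\beta\le\beta_{j_0}$, which has relative width $O(r^{-3/2})$ and in which the first boundedly many classes appear. We also do not exclude further transitions that change the structure by less than the error term in (ii) and (iii).

\subsection{Variational version}

Let $h(w)=w\log w-w+1$, and put
\[
S(W)=\int h(W),\qquad t(W)=\int\prod_{i<i'}W(x_i,x_{i'})\,dx_1\cdots dx_k,
\]
and $F_\beta(W)=S(W)+\beta t(W)$.

\begin{thm}[{Kwan and Pham~\cite[Corollary~1.2]{KP}}]\label{thm:KP}
Equation~\eqref{eq:count} holds, where $f(\beta)$ is the minimum of $F_\beta$ over all kernels.
\end{thm}

The main work of this paper is to identify the minimizers. The next statement then transfers the description to graphs. Its analogue for $G(n,p)$ is due to Jenssen, Perkins, Potukuchi, and Simkin~\cite{JPPS3}, and we deduce it from their counting theorem for hypergraphs.

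\begin{prop}\label{prop:transfer}
For fixed $r\ge3$ and $\beta,\eps>0$, almost every graph in $\Free$ is $\eps$-close to a minimizer of $F_\beta$.
\end{prop}

\subsection{Related work}

The threshold of~\cite{BMSW} was extended, up to a constant factor, to other forbidden graphs by Engelberg, Samotij, and Warnke~\cite{ESW}. The lower end of the critical window was analyzed in~\cite{JPPS1,JPPS2}, where it was also shown that some phase transition must occur. Variational formulas for the whole window were obtained independently in~\cite{JPPS3} and~\cite{KP}. Kwan and Pham solved the resulting problem for triangles in $G(n,p)$ and found exactly one transition. For the closely related lower tail problem of Zhao~\cite{Zhao}, Chin~\cite{Chin} proved that the constant minimizer is left by a jump, and Huang and Li~\cite{HL} solved the triangle case, again finding one transition. To our knowledge, the minimizers in the ordered part of the window have not previously been described for any clique other than the triangle.

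Structures that gain one part at a time are known in dense graphs, from the clique density theorem~\cite{Rei} and the work of Radin and Sadun~\cite{RS}. There the number of parts is forced by the edge density, whereas here it is selected by entropy. Our optimality conditions come from varying vertex weights, a technique that goes back to Motzkin and Straus~\cite{MS} and is used in~\cite{RS,Rei}.

\subsection{Outline of the paper}

Section~\ref{sec:outline} explains the cascade and sketches the proof. Section~\ref{sec:prelim} collects tools, and Section~\ref{sec:block} analyzes $j$-class kernels. In Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main} from a classification of minimizers, whose two cases occupy Sections~\ref{sec:unsat} and~\ref{sec:sat}. Appendix~\ref{sec:app} proves the tools and Proposition~\ref{prop:transfer}.

\subsection{Notation}

We write $|X|$ for Lebesgue measure, $Z_x=\{y:(x,y)\in Z\}$ for sections, $\|\cdot\|$ for the $L^2$ norm, and $(\mu\otimes\mu)(x,y)=\mu(x)\mu(y)$. Null sets are ignored. The letters $c$ and $C$ denote positive absolute constants that may change from line to line. Set
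\[
\ell=k^{-3/2}\log\beta,\qquad \tau=\log^2k.
\]
Unless $n$ is involved, asymptotic notation refers to an arbitrary sequence of pairs $(k,\beta)$ with $k\to\infty$ and $\ell k\to\infty$. A quantity is \emph{negligible} if it is $O(k^{-K})$ for every fixed $K$.

\section{Outline of the proof}\label{sec:outline}

\subsection{Why do the classes appear one at a time?}

Making a set of measure $\lambda/k$ independent costs entropy $\lambda^2/k^2$. A clique then has at most one vertex in this set, instead of about $\lambda$. Now raise the density of edges at the set by a factor $1+\delta$, and lower it elsewhere to keep $m$ fixed. This costs about $\lambda\delta^2/k$, and for $\lambda>1$ it multiplies the number of cliques by about $e^{-(\lambda-1)k\delta}$.

With $\delta\asymp k^{-1/2}$, one class thus buys a factor $e^{-\Theta(\sqrt k)}$ at cost $\Theta(k^{-2})$, and the best rate is obtained at $\lambda=3$. So a new class is added whenever $\log\beta$ grows by $\Theta(\sqrt k)$. This continues until the total cost reaches that of $T_r$, which is about $1/r$ and removes all cliques.

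\subsection{Sketch of the proof}

Let $W$ be a minimizer and let $Z$ be the set of pairs on which $W$ is tiny. We bound $t(W)$ from below by constructing a random $k$-set that avoids $Z$. A first construction, based on the Caro--Wei argument (see~\cite{AS}), determines $f$ asymptotically and shows that $Z$ has about the right degrees.

This is too coarse to count classes, since consecutive values of $j$ differ in cost by a relative amount of order $j^{-2}$. The key to going further is that, by the second-order condition for vertex weights, $1-W$ is nearly positive semidefinite. This forces $Z$ to split into clusters. A second random $k$-set, adapted to these clusters, shows that every departure from a $j$-class kernel has a cost proportional to its size. When $Z$ is as large as in $T_r$, a weighted form of Tur\'an's theorem is used instead.

\section{Preliminaries}\label{sec:prelim}

\subsection{Tools}

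Let $P$ be a symmetric probability measure on $[0,1]^k$ with density $\pi$ and two-point marginal density $\nu$, and let $D(P)=\int\pi\log\pi$. Jensen's inequality gives
\begin{equation}\label{eq:gibbs}
\log t(W)\ge N\int\nu\log W-D(P).
\end{equation}
The next three lemmas are proved in Appendix~\ref{sec:app}. The second is a form of the Local Lemma; compare~\cite{HSS}.

\begin{lemma}\label{lem:compact}
Let $W_n\ge0$ be symmetric, with $\int W_n\to1$ and $S(W_n)$ bounded. Then a subsequence converges in cut distance to a kernel $W$, and along it $S(W)\le\liminf S(W_n)$ and $t(W)\le\liminf t(W_n)$.
\end{lemma}

\begin{lemma}\label{lem:LLL}
Let $Y_1,Y_2,\dots$ be finitely many independent random variables, with a symmetric relation of conflict between values of distinct variables. Suppose that for every $i$ and every value $y$ of $Y_i$,
\[
\sum_{i'\ne i}\Pr(y\text{ conflicts with }Y_{i'})\le\delta_i(y)\le1/20.
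\]
Let $\bar\delta_i=\Ex\delta_i(Y_i)$ and let $\cE$ be the event that there is no conflict. Then $\Pr(\cE)\ge\exp(-4\sum_i\bar\delta_i)$. Moreover, conditioning on $\cE$ multiplies the joint density of at most three variables, at conflict-free values $y_i$, by $\exp\big(O\big(\sum(\delta_i(y_i)+\bar\delta_i)\big)\big)$, where the sum is over those variables.
\end{lemma}

\begin{lemma}\label{lem:poisson}
Let $Z\subseteq[0,1]^2$ be symmetric and $d(x)=k|Z_x|$. Let $\mu\colon[0,1]\to[0,3]$ satisfy $\mu d\le1-e^{-\tau}$ and vanish where $d>k^{1/10}$. Put $d(x,y)=k|Z_x\cap Z_y\cap\{\mu>0\}|$. There is a random subset $I$ of a Poisson process of intensity at most $6\tau k$ on $[0,1]$, containing no pair from $Z$, such that the following hold with $Y=|I|$.
\begin{enumerate}[(a)]
\item Points and ordered pairs of $I$ have intensities $k\mu$ and $k^2\mu_2$, where $\mu_2\le C$. Off $Z$ we have $0\le\mu_2-\mu\otimes\mu\le Cd(x,y)$, and also $\mu_2-\mu\otimes\mu\ge cd(x,y)$ if $\mu(x),\mu(y)\ge1/2$.
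\item $\Pr(|Y-\Ex Y|\ge k^{9/10})\le e^{-\sqrt k}$.
\item Suppose that $\int\mu\ge1+k^{-1/10}$ and that $\mu$ equals its maximum wherever $d\le1/6$. Then there is a symmetric $P$ with $D(P)\le C\tau^2(1+k\int d)$ whose marginal $\nu$ is at most $C$, vanishes on $Z$, and is at negligible $L^2$ distance from $\mu_2/\int\mu_2$.
\end{enumerate}
\end{lemma}

\subsection{Conditions satisfied by a minimizer}

Minimizers exist by Lemma~\ref{lem:compact}. Given one, write $S=S(W)$ and
\[
\kappa=\beta Nt(W),\quad M=e^{S+\kappa},\quad \deg(x)=\int W(x,y)\,dy,\quad H(x)=\int h(W(x,y))\,dy.
\]

\begin{lemma}\label{lem:EL}
Every minimizer $W$ satisfies $W\le M$ and
\begin{equation}\label{eq:row}
H(x)-S=\Big(\log M+\frac1{k-2}\Big)(\deg(x)-1).
\end{equation}
Moreover, $\langle g,Wg\rangle\le0$ for every $g\in L^2$ orthogonal to $1$ and $\deg$. If $\beta\le k^{-4}$, then $W=1$.
\end{lemma}

\begin{proof}
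Let $t_{xy}$ be the integral defining $t(W)$ with two variables fixed at $x,y$ and the factor $W(x,y)$ omitted. Differentiate $F_\beta(W(1+\eps g))$ for bounded symmetric $g$ with $\int Wg=0$. This shows that $\log W+\beta Nt_{xy}$ is constant on $\{W>0\}$, and integrating against $W$ identifies the constant as $\log M$. Thus $W\le M$ and
\begin{equation}\label{eq:EL}
W\log(M/W)=\beta NWt_{xy}.
\end{equation}

Next let $g$ be a bounded function on $[0,1]$ with $\int g=0$. Let $\mathcal L(\eps,u)$ be the value of $\int(uW\log(uW/M)-uW)+\beta t(uW)$ when Lebesgue measure is replaced by $(1+\eps g)\,dx$. By~\eqref{eq:EL}, $\partial_u\mathcal L(0,1)=0$. If $u(\eps)$ normalizes $uW$ to be a kernel for the new measure, then $\mathcal L(\eps,u(\eps))$ equals $F_\beta-1-\log M$ at this kernel, so it is minimal at $\eps=0$. Hence $\partial_\eps\mathcal L(0,1)=0$ for every $g$. By~\eqref{eq:EL}, this says that
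\[
\deg(x)+\frac{k-2}{k-1}\int W\log(M/W)\,dy
\]
is constant. The integral equals $\deg(x)\log M-H(x)-\deg(x)+1$, and~\eqref{eq:row} follows. If also $\langle g,\deg\rangle=0$, then $u(\eps)=1+O(\eps^2)$, and therefore
\[
0\le\tfrac12\partial_\eps^2\mathcal L(0,1)=\big\langle g,\big(W\log(W/M)-W+\beta NWt_{xy}\big)g\big\rangle=-\langle g,Wg\rangle.
\]
The inequality extends to $L^2$ by density.

Finally, let $\beta\le k^{-4}$. As $W$ is bounded and $h'(0)=-\infty$, we have $W>0$. Since $f(\beta)\le\beta$, we have $1\le M\le e^{N\beta}$, so $\beta Nt_{xy}\le\beta NM^{N-1}\le k^{-2}$ and $W\ge1/2$. Then $W-1-\log W\le2h(W)$, and~\eqref{eq:gibbs} with uniform $P$ gives $t(W)\ge1-2NS$. Thus $\beta\ge F_\beta(W)\ge\beta+(1-2N\beta)S$, which forces $S=0$.
\end{proof}

\section{On $j$-class kernels}\label{sec:block}

\subsection{The limiting problem}

Think of $j=sk$ classes of measure $\lambda/k$. For $s>0$ and $1<\lambda<1/s$, let
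\[
q(s,\lambda)=1+\frac{s(\lambda-1)^2}{\lambda(1-s\lambda)},\qquad
\Gamma_\ell(s,\lambda)=s\lambda^2+\frac{2\ell^2}{q(s,\lambda)^2-1}.
\]
Here $q(s,\lambda)=\int\mu^2$, where $\mu$ is the probability density that equals $1/\lambda$ on a set of measure $s\lambda$ and is constant elsewhere. Note that $q(s,\lambda(s))=q(s)$.

\begin{lemma}\label{lem:limit}
We have $L'>0$ on $[0,1/4]$. Let $0<\ell\le L(1/5)$ and $s_\ell=L^{-1}(\ell)$. On the region $s\lambda^2\le1$, the function $\Gamma_\ell$ has its unique minimum at $(s_\ell,\lambda(s_\ell))$, with value $\gamma(s_\ell)\le6\ell$. In the variables $(s/\ell,\lambda)$, the Hessian of $\Gamma_\ell/\ell$ at this point is positive definite uniformly in $\ell$. Points of the region with $\Gamma_\ell\le(1+o(1))\gamma(s_\ell)$ satisfy $s=(1+o(1))s_\ell$ and $\lambda=\lambda(s_\ell)+o(1)$.
\end{lemma}

\begin{proof}
On $(0,1/4]$ we have $(1+2s)q'(s)\ge1$ and $1<q\le5/4$. Therefore
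\[
(1+2s)(\log L^2)'=(1+2s)q'\Big(\frac{4q}{q^2-1}-\frac1q\Big)-6\ge\frac{71}{9}-6>0.
\]
Also $L'(0)>0$. Put $z=q(s,\lambda)-1$ and $u=1-1/\lambda$, so that
\[
s\lambda^2=\frac{z}{(z+u^2)(1-u)}.
\]
The region is $z\le u(1-u)$, so we may write $z=4s'(1-s')/3$ with $s'\le1/4$. For fixed $z$, the denominator has its maximum at $u=2(1-s')/3$, where its second derivative $2-6u$ is negative. This is the point $(s',\lambda(s'))$. Along the curve of these points,
\[
\frac{d}{ds}\Gamma_\ell(s,\lambda(s))=\frac{9(1-2s)}{(1+2s)^3}\Big(1-\frac{\ell^2}{L(s)^2}\Big).
\]
Hence the minimum is at $s_\ell$ and is nondegenerate. The same formula gives $\gamma'=2\eta L'$, so $\gamma$ is increasing, and $2\eta<6$ gives $\gamma\le6L$.

For uniformity, put $z=\ell\tilde z$. Then
\[
\frac{\Gamma_\ell}{\ell}=\frac{\tilde z}{(\ell\tilde z+u^2)(1-u)}+\frac{2}{\tilde z(2+\ell\tilde z)}.
\]
This extends smoothly to $\ell=0$, where it has a unique and nondegenerate minimum, and so does the change of variables from $(s/\ell,\lambda)$. Within the region, $\Gamma_\ell/\ell\le C$ confines $(\tilde z,u)$ to a compact subset of $(0,\infty)\times(0,1)$ independent of $\ell$. The remaining claims follow by compactness.
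\end{proof}

\subsection{The kernels $B_j$}

Let $\ell\le L(1/5)$. We let $(j/(k\ell),\lambda,\kappa\sqrt k)$ range over a small box of fixed size around $(s_\ell/\ell,\lambda(s_\ell),\eta(s_\ell))$, allowing real $j$. Put $s=j/k$ and $\alpha=s\lambda$. The three cells $\sigma\in\{AA,AR,RR\}$ on which a $j$-class kernel is nonzero have measures
\[
m_{AA}=\alpha^2(1-1/j),\qquad m_{AR}=2\alpha(1-\alpha),\qquad m_{RR}=(1-\alpha)^2.
\]
Choose one uniform point in each class and $k-j$ in the remainder, and order them randomly. The two-point marginal is then
\[
\nu_{AA}=\frac{k}{(k-1)\lambda^2},\quad \nu_{AR}=\frac{k-j}{(k-1)\lambda(1-\alpha)},\quad \nu_{RR}=\frac{(k-j)(k-j-1)}{k(k-1)(1-\alpha)^2},
\]
and the logarithm of the density is
\[
D_0=\log\Big[\frac{(k-j)!}{k!}\Big(\frac k\lambda\Big)^j(1-\alpha)^{-(k-j)}\Big].
\]
By the implicit function theorem, there are unique $w_\sigma,\bar w=1+O(\kappa)$ with
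\begin{equation}\label{eq:w}
w_\sigma\log(\bar w/w_\sigma)=\kappa\nu_\sigma,\qquad \sum_\sigma m_\sigma w_\sigma=1.
\end{equation}
They satisfy $w_\sigma=1+\kappa(1-\nu_\sigma)+O(1/k)$. Since $\nu_{AR}-\nu_{AA}$ and $\nu_{RR}-\nu_{AR}$ are at least $c$,
\begin{equation}\label{eq:order}
\log(w_{AA}/w_{AR})\ge ck^{-1/2},\qquad \log(w_{AR}/w_{RR})\ge ck^{-1/2}.
\end{equation}
Define
\begin{equation}\label{eq:Phi}
\Phi(j,\lambda,\kappa)=\sum_\sigma m_\sigma(w_\sigma+\kappa\nu_\sigma)\log w_\sigma+\frac\kappa N\Big(1+\log\frac{\beta N}{\kappa}-D_0\Big).
\end{equation}

\begin{lemma}\label{lem:model}
For $(j,\lambda)$ in a smaller box of fixed size, there is a unique $\kappa$ with $\partial_\kappa\Phi=0$; let $\Phi(j,\lambda)$ be the value there. For $j$ in a still smaller range of the same kind, $\Phi(j,\cdot)$ has a unique minimizer $\lambda^{(j)}$. Let $\Phi_j$, $\kappa_j$, and (for integer $j$) $B_j$ be the corresponding value, multiplier, and kernel. Then:
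\begin{enumerate}[(a)]
\item if $j=(1+o(1))s_\ell k$ and $\lambda=\lambda(s_\ell)+o(1)$, then $k\Phi(j,\lambda)=(1+o(1))\gamma(s_\ell)$, $\kappa\sqrt k=\eta(s_\ell)+o(1)$, and $\lambda^{(j)}=\lambda(s_\ell)+o(1)$;
\item $\Phi(j,\lambda)-\Phi_j\ge ck^{-2}(\lambda-\lambda^{(j)})^2$, \ $\partial_j^2\Phi_j\ge ck^{-3}$, \ and \ $\partial_j\kappa_j\le-ck^{-3/2}$;
\item $F_\beta(B_j)-\Phi_j$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\kappa=\eta k^{-1/2}$, treating $\eta$ as a variable. As $\alpha^2/j=s\lambda^2/k$, the sum in~\eqref{eq:Phi} is an analytic function of $(s,\lambda,\eta,k^{-1/2})$ near $k^{-1/2}=0$, and it vanishes at $s=0$. Its expansion in $k^{-1/2}$ begins with $k^{-1}(s\lambda^2-\eta^2(q^2-1)/2)$, where $q=q(s,\lambda)$. Also, $D_0$ and its first two derivatives in $(s/\ell,\lambda)$ are $O(\ell k)$. Consequently
\[
k\Phi=s\lambda^2-\tfrac12\eta^2(q^2-1)+2\eta\ell+o(\ell),
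\]
where the error is $o(\ell)$ in the $C^2$ norm in the variables $(s/\ell,\lambda,\eta)$.

The main term divided by $\ell$ is uniformly concave in $\eta$, and its maximum is $\Gamma_\ell(s,\lambda)/\ell$. Lemma~\ref{lem:limit} and the implicit function theorem give the existence claims, part (a), and the first two bounds in (b). For the third, let $\Gamma^*(s,\ell)$ be the local minimum of $\Gamma_\ell(s,\cdot)$, so that $\partial_\ell\Gamma^*=2\eta$. Differentiating $\partial_s\Gamma^*(s_\ell,\ell)=0$ gives $2\partial_s\eta=-\partial_s^2\Gamma^*/L'(s_\ell)\le-c/\ell$. This persists on a small box and under the perturbation, so $\partial_j\kappa_j\le-ck^{-1/2}/j$.

For (c), let $t_i$ be the contribution to $t(B_j)$ of the $k$-tuples with $i$ points in $A$. Then $t_i=0$ for $i>j$, and $\log t_j=N\sum m_\sigma\nu_\sigma\log w_\sigma-D_0$. By~\eqref{eq:w}, $\partial_\kappa\Phi=N^{-1}\log(\beta Nt_j/\kappa)$. So at the critical point $\kappa=\beta Nt_j$ and $\Phi_j=S(B_j)+\beta t_j$. By~\eqref{eq:order}, $t_{i+1}/t_i\ge e^{c\sqrt k}$ for $i<j$, so the other terms are negligible.
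\end{proof}

Since $F_\beta(T_r)=\log\frac r{r-1}$, we obtain
\begin{equation}\label{eq:upper}
f(\beta)\le\log\frac{r}{r-1},\qquad\text{and}\qquad kf(\beta)\le(1+o(1))\gamma(s_\ell)\quad\text{if }\ell\le L(1/5).
\end{equation}
In particular, $kf(\beta)\le(1+o(1))\min\{6\ell,1\}$ in all cases.

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Classification of minimizers}

\begin{prop}\label{prop:class}
Every minimizer $W$ satisfies one of the following.
\begin{enumerate}[(a)]
\item We have $\ell\le L(s_*)+o(1)$, and there is an integer $j=(1+o(1))s_\ell k$ such that $\delta_\square(W,B_j)$, $\kappa-\kappa_j$, and $f(\beta)-\Phi_j$ are negligible.
\item The quantities $\delta_\square(W,T_r)$, $\kappa$, and $f(\beta)-\log\frac r{r-1}$ are negligible.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) follows from Lemma~\ref{lem:EL} and Proposition~\ref{prop:transfer}.

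Since our sequence $(k,\beta)$ was arbitrary, there is a constant $C_0$ such that, when $k\ge C_0$ and $\log\beta\ge C_0\sqrt k$, Proposition~\ref{prop:class} and Lemma~\ref{lem:model} apply with all negligible quantities at most $k^{-200}$. Fix such a $k$. Say that a minimizer has \emph{type} $j$ in case (a), and type $r$ in case (b). The numbers $\kappa_j$ are at least $ck^{-1/2}$, decrease with $j$ in steps of at least $ck^{-3/2}$, and are continuous in $\beta$. Hence the type is determined by $\beta$ and $t(W)$, and for fixed $\beta$ a larger type means a smaller $t(W)$.

If $W$ and $W'$ are minimizers at $\beta<\beta'$, then $t(W)\ge t(W')$. Suppose that $W_i$ are minimizers at parameters decreasing to $\beta$. By Lemma~\ref{lem:compact} and the continuity of the concave function $f$, a subsequence converges to a minimizer at $\beta$, with convergence of $t$. This limit has the least $t$ among the minimizers at $\beta$. So all minimizers just to the right of $\beta$ have the largest type present at $\beta$. Likewise, all those just to the left have the smallest. The type is therefore a nondecreasing step function of $\beta$. At each jump there are minimizers with different values of $t$. They give distinct supporting lines of $f$, so $f$ is not differentiable there.

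Suppose that types $j<j'<r$ occur at the same $\beta$. If $j'\ge j+2$, then the convexity in Lemma~\ref{lem:model}(b) gives $\Phi_{j+1}\le f(\beta)-ck^{-3}$, contradicting Lemma~\ref{lem:model}(c). So the type increases by one at each jump, except at the jump to $r$.

At $\log\beta=C_0\sqrt k$, the type is less than an absolute constant $j_0$. By Proposition~\ref{prop:class} and~\eqref{eq:upper}, the jump to $r$ occurs at $\ell=L(s_*)+o(1)$. Let $\beta_{J+1}$ be this point, let $J$ be the type just before it, and let $\beta_j$ be the jump to type $j$. The relation $j=(1+o(1))s_\ell k$ gives the asymptotics of $J$ and $\beta_j$. Proposition~\ref{prop:transfer} completes the proof.
\end{proof}

\subsection{Setup}

It remains to prove Proposition~\ref{prop:class}. Fix a minimizer $W$ and let
\[
Z=\{W<e^{-\tau}\},\qquad d(x)=k|Z_x|.
\]
On $Z$, the difference $h(W)-1$ is negligible. Hence, by~\eqref{eq:upper},
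\begin{equation}\label{eq:apriori}
\int d\le(1+o(1))kS=O(\min\{\ell,1\}),\qquad t(W)\le1/\beta=\exp(-\ell k^{3/2}).
\end{equation}
Let $\eps_0>0$ be a small absolute constant, chosen in Section~\ref{sec:sat}. We call $W$ \emph{unsaturated} if $\int\min\{3,1/d\}\ge1+\eps_0$, and \emph{saturated} otherwise. These cases lead to (a) and (b), respectively.

\section{The unsaturated case}\label{sec:unsat}

\subsection{Approximate structure}

\begin{lemma}\label{lem:rough}
We have $\ell\le L(s_*)+o(1)$. Moreover, with $s=s_\ell$ and $\lambda=\lambda(s)$, there is a set $V$ such that:
\begin{enumerate}[(a)]
\item $|V|=(1+o(1))s\lambda$, $d=\lambda+o(1)$ uniformly on $V$, and $\int_{V^c}d=o(\ell)$;
\item the pairs outside $Z$ with $W\le1/2$ have measure $o(\ell/k)$;
\item $M=1+O(k^{-1/2})$ and $H\le C/k$, and $\psi=\sqrt k(\deg-1)$ satisfies $|\psi|\le C$ and has mean at least $c$ on $V$.
\end{enumerate}
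\end{lemma}

\begin{proof}
Choose $\rho_1\le3$ with $\int\min\{\rho_1,1/d\}=1+k^{-1/20}$. Dividing by this number, we obtain a probability density $\mu_0$ capped at $\rho_0=\rho_1/(1+k^{-1/20})$. Wherever $\mu_0<\rho_0$, we have $d=(1+o(1))/\mu_0$.

Apply Lemma~\ref{lem:poisson} with $\mu=(1-e^{-\tau})\min\{\rho_1,1/d\}\one[d\le k^{1/10}]$, and take $P$ from part (c). Then $D(P)=o(\ell k^{3/2})$. We have $\iint d(x,y)\le k^{-9/10}\int d$ and $|Z|=k^{-1}\int d$, and $\{d>k^{1/10}\}$ has measure at most $k^{-1/10}\int d$. Therefore
\[
\|\nu-\mu_0\otimes\mu_0\|^2=o(\min\{\ell,1\}).
\]
Call a pair \emph{soft} if $|W-1|\le k^{-1/4}$. Let $U$ equal $W-1$ on soft pairs and $0$ elsewhere. On other pairs $|W-1|\le Ck^{1/4}h(W)$, and off $Z$ we have $W-1-\log W\le C\tau h(W)$. Since $\int(W-1)=0$ and $\nu\le C$, inequalities~\eqref{eq:gibbs} and~\eqref{eq:apriori} give
\[
\ell k^{3/2}\le N\langle1-\nu,U\rangle+O(k^{9/4}S)+D(P).
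\]
As $\|U\|^2=O(S)$, it follows that
\begin{equation}\label{eq:CS}
\langle1-\mu_0\otimes\mu_0,U\rangle\ge(2-o(1))\ell k^{-1/2}.
\end{equation}
Let $q_0=\int\mu_0^2$, so that $1<q_0\le3$ and $\|1-\mu_0\otimes\mu_0\|^2=q_0^2-1$. Let $S'$ be the integral of $h(W)$ over the pairs that are neither soft nor in $Z$. By~\eqref{eq:CS} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:chain}
k(S-S')\ge(1-o(1))\Big(\int d+\frac k2\|U\|^2\Big)\ge(1-o(1))\Big(\int d+\frac{2\ell^2}{q_0^2-1}\Big).
\end{equation}

Put $v=\rho_0-\mu_0$, $a=\int v\mu_0/\int v\in(0,1)$, and $\alpha_0=(\rho_0-1)/(\rho_0-a)$. The function equal to $a$ on a set of measure $\alpha_0$ and to $\rho_0$ elsewhere has the same first two moments as $\mu_0$. Thus $q_0=q(s_0,\lambda_0)$, where $\lambda_0=1/a$ and $s_0=\alpha_0a$. The function $\varphi(u)=1/(u(\rho_0-u))$ is strictly convex, so Jensen's inequality with weight $v$ gives
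\begin{equation}\label{eq:jensen}
(1+o(1))\int d\ge\int_{v>0}\frac1{\mu_0}=\int_{v>0}v\,\varphi(\mu_0)\ge(\rho_0-1)\varphi(a)=s_0\lambda_0^2.
\end{equation}
Hence $\Gamma_\ell(s_0,\lambda_0)\le(1+o(1))kS\le(1+o(1))\min\{6\ell,1\}$. The second term of $\Gamma_\ell$ is at least $\ell^2/4$, so $s_0\lambda_0^2\le1$ for large $k$. Now Lemma~\ref{lem:limit}, the monotonicity of $\Gamma_\ell$ in $\ell$, and~\eqref{eq:upper} show that $\ell\le L(s_*)+o(1)$, $s_0=(1+o(1))s$, and $\lambda_0=\lambda+o(1)$. They also show that~\eqref{eq:chain} and~\eqref{eq:jensen} are tight up to $o(\ell)$, and that $kS'=o(\ell)$. This proves (b).

Outside any fixed neighborhood of $a$, the function $\varphi$ exceeds its tangent at $a$ by at least a constant multiple of $\varphi$. Tightness in~\eqref{eq:jensen} therefore gives (a) for $V=\{|\mu_0-a|\le\eps\}$, where $\eps\to0$ slowly enough.

Tightness in the Cauchy--Schwarz inequality shows that $U$ is within $o(\sqrt{\ell/k})$ in $L^2$ of $(\eta(s)+o(1))k^{-1/2}(1-\mu_0\otimes\mu_0)$. Since $|V|\asymp\ell$, the mean of $\deg-1$ on $V$ is
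\[
(\eta(s)(1-a)+o(1))k^{-1/2}+O(k^{1/4}S/|V|)\ge ck^{-1/2}.
\]
The mean of $H$ on $V$ is at most $S/|V|=O(1/k)$. Averaging~\eqref{eq:row} over $V$ gives $\log M=O(k^{-1/2})$. As $\deg\le M$, equation~\eqref{eq:row} now gives $H\le C/k$ everywhere. Finally, $h(\deg(x))\le H(x)$ gives $|\psi|\le C$.
\end{proof}

\subsection{Clusters}

Let $d_0$ and $\theta$ be small absolute constants, chosen in Section~\ref{sec:compare}. The constants $c,C$ do not depend on them.

\begin{lemma}\label{lem:cluster}
There are disjoint sets $A_i$, called \emph{clusters}, such that $\lambda_i=k|A_i|\in[d_0,C]$ and $W=o(1)$ uniformly on each $A_i^2$. Every pair of $Z$ that has an endpoint with $d\ge d_0$ lies inside a cluster.
\end{lemma}

\begin{proof}
Let $K=1-W/M$, which takes values in $[0,1]$. Let $g_1$ be the multiple of $\one_V/|V|-1$ with $\langle g_1,\psi\rangle=1$. By Lemma~\ref{lem:rough}(c), $\|g_1\|_1\le C$ and $\|K1\|_\infty=O(k^{-1/2})$. Also $K\le M-1+\sqrt{2h(W)}$, so
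\[
|(Kg_1)(x)|\le Ck^{-1/2}+C\sqrt{H(x)/|V|}=O\big((\ell k)^{-1/2}\big)=o(1).
\]
For $g\in L^2$, the function $g^*=g-\langle g,1\rangle-\langle g,\psi\rangle g_1$ is orthogonal to $1$ and $\deg$. So $\langle g^*,Kg^*\rangle\ge0$ by Lemma~\ref{lem:EL}. Expanding, this form equals $\langle g,\tilde Kg\rangle$, where $\|\tilde K-K\|_\infty\le\delta$ for some $\delta=o(1)$. We may take $\delta\ge e^{-\tau}$.

Write $\tilde K=\sum\sigma_ie_i\otimes e_i$ with $\sigma_i>0$ and orthonormal $e_i$, and let $v_x=(\sqrt{\sigma_i}e_i(x))_i$. The Cauchy--Schwarz inequality for $\tilde K$, applied to $g$ and normalized indicator functions, gives $\|\tilde Kg\|_\infty^2\le(1+\delta)\langle g,\tilde Kg\rangle$. Applying this to countably many finite combinations of the $e_i$ shows that $|v_x|^2\le1+\delta$. Hence $\tilde K(x,y)=\langle v_x,v_y\rangle$.

Let $\eps=3\sqrt\delta$ and $\Omega=\{x:|v_x|\ge1-\eps\}$, and measure the distance between $x$ and $y$ by $|v_x-v_y|$. If $(x,y)\in Z$, then $\tilde K(x,y)\ge1-2\delta$, so $x$ and $y$ lie in $\Omega$ at distance less than $\eps$. Conversely, points of $\Omega$ at distance at most $u$ have $W\le M(3\eps+u^2/2)$. Since $H\le C/k$, a ball of radius $1/2$ in $\Omega$ has measure at most $C/k$. If $d(x)\ge d_0$, then the open ball of radius $\eps$ around $x$ has measure at least $d_0/k$.

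Link two points of $\{d\ge d_0\}$ if their distance is less than $2\eps$. A chain of links that reaches distance $5\eps i$ from its start contains $i$ points with disjoint $\eps$-balls, all within $5\eps i+3\eps$ of the start. So each connected component has diameter $O(\eps/d_0)=o(1)$. The open $\eps$-neighborhoods of the components in $\Omega$ are the required sets.
\end{proof}

Let $Z_1=Z\setminus\bigcup A_i^2$ and $d_1(x)=k|(Z_1)_x|$, so that $d_1<d_0$. For $x\in A_i$ let $\omega(x)=k|A_i\setminus Z_x|$, and let $\omega_i=k^2|A_i^2\setminus Z|$. Call a cluster a \emph{class} if $\lambda_i\ge0.3\lambda$, and \emph{small} otherwise. Let $j$ be the number of classes, $A$ their union, $\alpha=|A|$, $\bar\lambda=k\alpha/j$, and $R=A^c$. We measure the deviation from a $j$-class kernel by $\xi=\xi_1+\xi_2+\xi_3+\xi_4$, where
\[
\xi_1=\sum_{\text{classes}}(\lambda_i-\bar\lambda)^2,\quad \xi_2=\sum_{\text{classes}}\omega_i,\quad \xi_3=\#\{\text{small clusters}\},\quad \xi_4=k^2|Z_1|.
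\]

By Lemma~\ref{lem:rough}(b), the sum of all $\omega_i$ is $o(\ell k)$. The set $V$ is covered by the clusters. On $A_i\cap V$ we have $\lambda_i=d+\omega$, and on $A_i\setminus V$ we have $\lambda_i\le d+\omega$. By Lemma~\ref{lem:rough}(a), the clusters cover only measure $o(\ell)$ outside $V$, and $\sum_i|\lambda_i-\lambda|=o(\ell k)$. Also $\xi_4\le k\int_{V^c}d$. Consequently
\begin{equation}\label{eq:near}
j=(1+o(1))sk,\qquad \bar\lambda=\lambda+o(1),\qquad \xi=o(k).
\end{equation}

\subsection{A random clique adapted to the clusters}

Let $\kappa'$, $\bar w$, $w_\sigma$, $\nu_\sigma$, and $D_0$ be the quantities that Section~\ref{sec:block} attaches to $(j,\bar\lambda)$. Let $w'$ and $\nu'$ be the symmetric functions with values $w_\sigma$ and $\nu_\sigma$ on all of $A\times A$, $A\times R$, and $R\times R$. Let $\cO$ be the set of pairs that lie neither in $Z$ nor inside a cluster.

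\begin{lemma}\label{lem:clique}
There is a symmetric $P$, whose marginal $\nu$ is at most $C$ and vanishes on $Z$, such that:
\begin{enumerate}[(a)]
\item the number $n_A$ of points in $A$ is always at least $j$, and $\Ex(n_A-j)\ge\theta\xi_2/2$;
\item $D(P)\le D_0+C\xi$;
\item $\kappa'^2\int_\cO(\nu-\nu')^2\le k^{-2}\big(1.84\,\xi_1+C\theta^2\xi_2+Cd_0\xi_4+o(\xi)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho=(k-j)/(k(1-\alpha))=3/\lambda+o(1)$, and let $R_0$ be $R$ with the small clusters removed. Make the following independent choices.
\begin{itemize}
\item In each class, choose a uniform pair from $A_i^2\setminus Z$ with probability $\theta\omega_i$, and one uniform point otherwise.
\item In each small cluster, choose one uniform point with probability $\rho\lambda_i<1$, and nothing otherwise.
\item Choose $k-j$ uniform points of $R_0$, called \emph{fillers}.
\end{itemize}
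Condition on the event $\cE$ that no two chosen points form a pair in $Z_1$. If the clusters received $j+n_+$ points, delete $n_+$ fillers at random; note that $n_+\le j+\xi_3\le k/8$. Order the remaining $k$ points randomly.

Before conditioning, the chosen points have intensity at most $Ck$. So Lemma~\ref{lem:LLL} applies to these choices, with $\delta_i(y)=C\sum_{x\in y}d_1(x)=O(d_0)$ and $\sum\bar\delta_i\le C\xi_4$. This gives (a), the bound $\nu\le C$, and $\Pr(\cE)\ge e^{-C\xi_4}$. It also shows that the expected number of extra points outside the clusters of two given points, conditioned on those points being chosen, is at most $C\xi$.

A $k$-tuple determines the choices made in the clusters. A pair in a class has density $2\theta k^2$, and a point in a small cluster has density $\rho k$. Hence the density of $P$ is at most
\[
\frac{1}{\Pr(\cE)}\cdot\frac{(k-j-n_+)!}{k!}\,|R_0|^{-(k-j-n_+)}(Ck)^{n_+}\prod_{\text{classes}}\frac{k}{\lambda_i}
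\le e^{D_0+C(n_++\xi_3+\xi_4)}\prod_{\text{classes}}\frac{\bar\lambda}{\lambda_i}.
\]
As $\bar\lambda$ is the mean of these $\lambda_i$, the last product is at most $e^{C\xi_1}$. Since $\Ex n_+\le C\xi$, this proves (b).

Let $\mu'$ equal $1/\bar\lambda$ on $A$, let $\mu''$ equal $1/\lambda_i$ on each class $A_i$, and let both equal $\rho$ on $R$. Note that $\nu'=(1+O(1/k))\mu'\otimes\mu'$. Define $e(x)$ to be $d_1(x)$, plus the mean of $d_1$ on the cluster of $x$ if there is one, plus $\theta(\omega(x)+\omega_i)$ if $x$ lies in a class $A_i$, plus $1/k$ if $x$ lies in a small cluster. Then on $\cO$,
\[
\nu(x,y)=\nu'(x,y)\,\frac{\mu''(x)\mu''(y)}{\mu'(x)\mu'(y)}+O\big(e(x)+e(y)+\xi/k\big).
\]
Indeed, the main term is exact if there are no small clusters, no doubled classes, and no conditioning. The conditioning is accounted for by Lemma~\ref{lem:LLL}, and doubled classes by the terms with $\theta$. Replacing $R$ by $R_0$, and deleting fillers on account of other clusters, changes the density by $O(\xi/k)$. A point in a small cluster causes a further relative change $O(1/k)$.

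We have $k\int e^2\le C(d_0\xi_4+\theta^2\xi_2)+o(\xi)$, and $(\xi/k)^2=o(\xi/k)$. The function $\mu''-\mu'$ is orthogonal to $\mu'$, so
\[
\|\mu''\otimes\mu''-\mu'\otimes\mu'\|^2=(2q(s)+o(1))\|\mu''-\mu'\|^2=\frac{2q(s)+o(1)}{k}\sum_{\text{classes}}\frac{(\lambda_i-\bar\lambda)^2}{\lambda_i\bar\lambda^2}.
\]
By Lemma~\ref{lem:model}(a), $k\kappa'^2q(s)=\lambda^3/4+o(1)$. Since $\lambda_i\ge0.3\lambda$, multiplying the last display by $\kappa'^2$ gives at most $(5/3+o(1))\xi_1/k^2$. The inequality $(a+a')^2\le1.1a^2+11a'^2$ yields (c).
\end{proof}

\subsection{Comparison with a $j$-class kernel}\label{sec:compare}

Let $\chi=\kappa/\kappa'-1-\log(\kappa/\kappa')\ge0$, so that
\[
\beta t(W)=\frac{\kappa'}N\Big(1+\log\frac{\beta Nt(W)}{\kappa'}+\chi\Big).
\]
Put $G(w,\nu)=(w+\kappa'\nu)\log(w/\bar w)-w$. Apply~\eqref{eq:gibbs} with the measure from Lemma~\ref{lem:clique}, and subtract~\eqref{eq:Phi}. As $\int W=\int\nu=\sum m_\sigma w_\sigma=\sum m_\sigma\nu_\sigma=1$, we obtain
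\begin{equation}\label{eq:compare}
f(\beta)-\Phi(j,\bar\lambda)\ge\int G(W,\nu)-\sum_\sigma m_\sigma G(w_\sigma,\nu_\sigma)+\frac{\kappa'}{N}(\chi-C\xi).
\end{equation}
Here $\kappa'\xi/N=o(\xi/k^2)$. On $Z$, the function $G(W,\nu)$ is negligible. On the remaining pairs outside $\cO$ we have $e^{-\tau}\le W=o(1)$, so $G(W,\nu)\ge-o(1)$; these pairs have measure $O(\xi/k^2)$.

On $\cO$, put $v=W/w'$. By~\eqref{eq:w},
\begin{align*}
G(W,\nu)={}&G(w',\nu')+\kappa'(\nu-\nu')\log(w'/\bar w)\\
&+\big[w'h(v)-\kappa'\nu(v-1-\log v)+\kappa'(\nu-\nu')(v-1)\big].
\end{align*}
We treat the three terms in turn.

First, $G(w',\nu')=-1+o(1)$ is constant on each cell, and $\sum_{\text{classes}}|A_i|^2-\alpha^2/j=\xi_1/k^2$. Therefore
\[
\int_\cO G(w',\nu')-\sum_\sigma m_\sigma G(w_\sigma,\nu_\sigma)\ge(1-o(1))k^{-2}\big(\xi_1+d_0^2\xi_3+\xi_4\big).
\]

Second, let $\phi(i)$ be the mean of $\log(w'/\bar w)$ over the pairs of a $k$-set with $i$ points in $A$. By~\eqref{eq:order}, $\phi(i+1)-\phi(i)\ge ck^{-3/2}$. Since $\log(w'/\bar w)=O(\kappa')$, Lemma~\ref{lem:clique}(a) gives
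\[
\kappa'\int_\cO(\nu-\nu')\log\frac{w'}{\bar w}=\kappa'\big(\Ex\phi(n_A)-\phi(j)\big)+O\Big(\frac{\kappa'^2\xi}{k^2}\Big)\ge\frac{c\theta\xi_2-o(\xi)}{k^2}.
\]

Third, $e^{-\tau}/2\le v\le1+o(1)$. Hence $v-1-\log v\le C\tau h(v)$ and $h(v)\ge(1/2-o(1))(v-1)^2$. As $\kappa'\tau=o(1)$, completing the square shows that the bracket is at least
\[
h(v)/100-0.51\,\kappa'^2(\nu-\nu')^2.
\]

Substitute these bounds and Lemma~\ref{lem:clique}(c) into~\eqref{eq:compare}. Up to a negligible error, $f(\beta)-\Phi(j,\bar\lambda)$ is at least
\[
\frac{0.06\,\xi_1+(c\theta-C\theta^2)\xi_2+d_0^2\xi_3+(1-Cd_0)\xi_4-o(\xi)}{k^2}+\frac1{100}\int_\cO h(v)+\frac{\kappa'\chi}{N}.
\]
Fix $\theta$ and $d_0$ so small that all four coefficients are positive. On the other hand, $f(\beta)\le F_\beta(B_j)$, which is $\Phi_j$ up to a negligible error, and $\Phi_j\le\Phi(j,\bar\lambda)$. It follows that $\xi$, $\int_\cO h(v)$, $\chi$, $f(\beta)-\Phi_j$, and $\Phi(j,\bar\lambda)-\Phi_j$ are all negligible. By Lemma~\ref{lem:model}(b), so is $\bar\lambda-\lambda^{(j)}$. Thus $\kappa-\kappa_j$ is negligible, and $W$ is at negligible $L^1$ distance from a relabeling of $B_j$. Together with~\eqref{eq:near}, this proves alternative (a) of Proposition~\ref{prop:class}.

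\section{The saturated case}\label{sec:sat}

Since $\min\{3,1/d\}\ge2-d$, we have $\int d\ge1-\eps_0$. By~\eqref{eq:upper} and~\eqref{eq:apriori}, $\ell\ge1/10$, and so $t(W)\le\exp(-k^{3/2}/10)$. Let $w_r=r/(r-1)$ and $u=r/k$. We have
\begin{equation}\label{eq:turan}
0\ge S-\log w_r=w_r\Big(\int h(W/w_r)-\frac1r\Big).
\end{equation}
Put $\sigma=k\int_{Z^c}h(W/w_r)$. Then $\int d+\sigma\le1/u$ up to a negligible error.

Apply Lemma~\ref{lem:poisson} with $\mu=(1-e^{-\tau})\min\{3,1/d\}\one[d\le3]$. Let $\zeta=\min\{(ud-1)^2,|ud-1|\}$. Using $1/d-2u+u^2d=(ud-1)^2/d$, one checks that $\min\{3,1/d\}\one[d\le3]\ge2u-u^2d+c\zeta$. Hence, up to a negligible error,
\begin{equation}\label{eq:EY}
r+u^2\sigma k+ck\int\zeta\le\Ex Y\le(1+\eps_0)k.
\end{equation}

Let $X$ be the sum of $h(W/w_r)$ over the pairs in $I$. As $\mu_2\le C$, there is an absolute constant $C_1$ with $\Ex X\le C_1\sigma k/4$. Consider the event
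\[
\cE=\{Y\ge k\text{ and }X\le3C_1\eps_0k\}.
\]
Off $Z$, we have $\log(1/W)\le C\sqrt{h(W/w_r)}+C\tau h(W/w_r)$. So on $\cE$, the product of $W$ over the pairs of any $k$-subset of $I$ is at least $\exp(-Ck\sqrt X-C\tau X)\ge\exp(-C\sqrt{\eps_0}\,k^{3/2})$. Summing this product over all $k$-subsets of the underlying Poisson process gives
\[
\Pr(\cE)\exp(-C\sqrt{\eps_0}\,k^{3/2})\le(6\tau k)^k\,t(W).
\]
We fix $\eps_0$ so small that this makes $\Pr(\cE)$ negligible.

By Lemma~\ref{lem:poisson}(b), the event $Y>(1+2\eps_0)k$ also has negligible probability. Outside these two events, $(Y-r)_+\le X/C_1$. Each moment of $Y$ is polynomial in $k$, so $\Ex(Y-r)_+\le\sigma k/4$ up to a negligible error. Comparing with~\eqref{eq:EY}, we find that $\sigma$, $\int\zeta$, and $\Ex|Y-r|$ are negligible. Hence so are $\Pr(Y\ne r)$, $\operatorname{Var}Y$, $\int|d-1/u|$, and $\int|\mu-u|$.

Now
\[
\operatorname{Var}Y=k\int\mu-k^2\int_Z\mu\otimes\mu+k^2\int_{Z^c}(\mu_2-\mu\otimes\mu),
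\]
and the first two terms cancel up to a negligible error. By Lemma~\ref{lem:poisson}(a), $\int_{Z^c}|Z_x\cap Z_y|$ is negligible. This integral also equals $\int|Z_z^2\setminus Z|\,dz$. As $\mu$ and $\mu_2$ are bounded, the sums
\[
\sum_{x\ne y\in I}|Z_x\cap Z_y|,\qquad \sum_{z\in I}|Z_z^2\setminus Z|,\qquad \sum_{z\in I}\Big||Z_z|-\frac1r\Big|
\]
have negligible expectation. Choose an outcome with $Y=r$ in which all three are negligible.

Up to negligible errors, the sets $Z_z$ with $z\in I$ partition $[0,1]$ into $r$ equal parts, and $Z$ contains their squares. Since $|Z|-1/r$ is negligible, $Z$ contains only a negligible set of other pairs. As $\sigma$ is negligible, $W$ is at negligible $L^1$ distance from a relabeling of $T_r$. By~\eqref{eq:turan}, $S-\log w_r$ is negligible, and $S\le f(\beta)\le\log w_r$ shows that $\kappa=N(f(\beta)-S)$ is too. This proves alternative (b) of Proposition~\ref{prop:class}.

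\appendix

\section{Omitted proofs}\label{sec:app}

\subsection{Tools}

\begin{proof}[Proof of Lemma~\ref{lem:compact}]
Apply the proof of compactness of graphons~\cite{Lov}, with common partitions, to the truncations $\min\{W_n,i\}$ for all integers $i\ge2$. After relabeling and passing to a subsequence, each truncation converges in cut norm to some $W^i$, and the $W^i$ increase to a limit $W$. Since $\int(W_n-i)_+=O(1/\log i)$ uniformly in $n$, we have $W_n\to W$ in cut norm. The bound on $S$ follows from convexity. Finally, $t(W)=\sup_it(W^i)\le\liminf t(W_n)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:LLL}]
Let $\cE_B$ be the event that there is no conflict among the variables indexed by $B$. We claim that for $i\notin B$, given $\cE_B$, a value $y$ of $Y_i$ conflicts with one of these variables with probability at most $2\delta_i(y)$. By induction on $|B|$, for $i'\in B$ we have
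\[
\Pr(\cE_B\mid\cE_{B-i'})\ge1-2\bar\delta_{i'}\ge1/2.
\]
Since $Y_{i'}$ is independent of $\cE_{B-i'}$, conditioning on $\cE_B$ at most doubles the probability of any event determined by $Y_{i'}$. A union bound proves the claim, and the displayed inequality gives the bound on $\Pr(\cE)$.

Let $B$ index all but the given variables. The required ratio of densities is $\Pr(\cE_B)/\Pr(\cE)$ times the probability, given $\cE_B$, that no $y_i$ has a conflict. The display and the claim bound these two factors.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:poisson}]
Let $\Omega=\{\mu>0\}$ and $d'(x)=k|Z_x\cap\Omega|$. Define $T(x)$ by $\int_0^{T(x)}e^{-ud'(x)}\,du=\mu(x)$. If $d'\le1/6$, then $T\le\mu+\mu^2d'$, and otherwise $T\le6\tau$. In both cases $0\le T-\mu\le C\tau d$.

Take a Poisson process on $\Omega\times[0,6\tau]$ with intensity $k$. Put $x$ in $I$ if $(x,u)$ is a point of the process, $u\le T(x)$, and there is no point in $Z_x\times[0,u)$. By the Mecke formula~\cite{LP}, $I$ has intensity $k\mu$, and off $Z$,
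\[
\mu_2(x,y)=\int_0^{T(x)}\!\!\int_0^{T(y)}\exp\big(-ud'(x)-u'd'(y)+\min\{u,u'\}\,d(x,y)\big)\,du'\,du.
\]
The positive term in the exponent is at most half the sum of the other two in absolute value. Also $\int_0^{T(x)}(1+u)e^{-ud'(x)/2}\,du\le C$. These facts give the upper bounds in (a). For the last lower bound, integrate over $[0,1/2]^2$ only.

For (b), reveal the points in order of $u$. The compensator of $Y$ is $Q=k\int\min\{T(x),u_x\}\,dx\le6\tau k$, where $u_x$ is the first time at which a point appears in $Z_x$. By Bernstein's inequality for martingales, $|Y-Q|\le k^{9/10}/2$ except with probability $\exp(-ck^{4/5}/\tau)$. Adding one point changes $Q$ by at most $6\tau k^{1/10}$. By the bounded differences inequality, $|Q-\Ex Q|<k^{9/10}/2$ except with probability $\exp(-ck^{3/5}/\tau^3)$.

For (c), weight the outcomes by $Y(Y-1)\one[Y\ge k]$, and let $P$ be the law of a uniformly random sequence of $k$ distinct points of $I$. By (b), the total weight $Q_0$ differs negligibly from $k^2\int\mu_2$, and $\nu\le k^2\mu_2/Q_0$. This gives the claims about $\nu$.

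Let $\Theta=k\int T$, and let $Y'$ be the number of points with $u\le T(x)$ that were not put in $I$. By the Mecke formula, the joint density of the sequence $(x_1,\dots,x_k)$ and the event $Y'=i$ is at most
\[
\frac{\prod_a kT(x_a)}{Q_0}\sum_{i'\ge i}\frac{e^{-\Theta}\Theta^{i'}}{i'!}\cdot\frac{(i'-i)!}{(i'-i+k-2)!}\le\frac{\Theta^{i+2}}{Q_0}\prod_a\frac{T(x_a)}{\int T}.
\]
Now $D(P)$ is at most the relative entropy of this joint law with respect to the product of Lebesgue measure and the weights $2^{-i-1}$. Therefore
\[
D(P)\le C\log k\cdot(1+\Ex_PY')+k\,\Ex_P\log\Big(T(x_1)\Big/\int T\Big).
\]
By (b), $\Ex_PY'\le Ck\int(T-\mu)+1\le C\tau k\int d+1$. If $\rho=\max\mu$, then $T\le\rho(1+C\tau d)$ and $\int T\ge\max\{1,\rho-18\int d\}$. As the marginals of $P$ are bounded, the last term is at most $C\tau k\int d$.
\end{proof}

\subsection{From kernels to graphs}

In this subsection $k$ and $\beta$ are fixed and $n\to\infty$. We use the following result, in which $\Delta_i$ is the largest number of edges containing a given set of $i$ vertices.

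\begin{thm}[{\cite[Theorem~1.4]{JPPS3}}]\label{thm:JPPS}
Let $\cH$ be an $N$-uniform hypergraph on $V$ with maximum degree $\Delta\to\infty$. Suppose that $\Delta_i=o(\Delta^{(N-i)/(N-1)})$ for $2\le i<N$, and that the links of any two vertices share $o(\Delta)$ sets. If $p_1=\Theta(\Delta^{-1/(N-1)})$, then the logarithm of the probability that a $p_1$-random subset of $V$ is independent equals
\[
\max_{x\in[0,1]^V}\Big[\sum_{v\in V}\Big(x_v-p_1-x_v\log\frac{x_v}{p_1}\Big)-\sum_{e\in\cH}\prod_{v\in e}x_v\Big]+o(p_1|V|).
\]
\end{thm}

We shall add random edges to the hypergraph of cliques, so as to force the maximizer $x$ to resemble a given family of graphs. Let $\|\cdot\|_6$ be the Schatten $6$-norm of an integral operator. Thus $\|W\|_6^6$ is the density of $6$-cycles, and $\|W\|_\square\le\|W\|_6$. For a partition $\cP$, let $W_\cP$ be the average of $W$ over the cells of $\cP$. Averaging contracts Schatten norms. The Clarkson--McCarthy inequality~\cite{Mc}, applied to $(W\pm W_\cP)/2$, therefore gives
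\begin{equation}\label{eq:clarkson}
\|W\|_6^6-\|W_\cP\|_6^6\ge2^{-5}\|W-W_\cP\|_\square^6.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
Write $f=f(\beta)$. By Lemma~\ref{lem:compact}, choose $\eps'>0$ with $(320\eps')^{1/6}<\eps/4$ such that every symmetric $W\ge0$ with $|\int W-1|\le\eps'$ and $F_\beta(W)\le f+4\eps'$ is within $\eps/2$ of a minimizer. Let $\delta$ be much smaller than $\eps'$, and such that $F_\beta(W)\ge f-\eps'$ whenever $|\int W-1|\le4\delta$.

Let $\cF$ consist of the graphs in $\Free$ that are not $\eps$-close to a minimizer, and let $\Pr_p$ be the law of $G(n,p)$. By Theorem~\ref{thm:KP}, it suffices to show that $\Pr_p(\cF)\le e^{-(f+\eps')m}$ for large $n$. Suppose that this fails along a subsequence.

\medskip\noindent\textbf{Cleaning the graphs.}
We use the deletion argument of R\"odl and Ruci\'nski~\cite{RR}. Suppose that after deleting any $\delta m/2$ edges, a graph still has more than $K$ times the expected number of $4$-cycles. Then it has $K^{\delta m/8}$ times the expected number of sequences of $\delta m/8$ edge-disjoint $4$-cycles, so this event has probability at most $K^{-\delta m/8}$. The same applies to two-edge paths. Taking $K$ large, we may assume that in each $G\in\cF$ both counts are at most $K$ times their means after deleting $\delta m$ edges. Deleting $\delta m$ more edges, we obtain $G'$ with maximum degree $O(np)$ such that $W_{G'}$ has bounded Schatten $4$-norm.

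For small $\delta_1$, the operator $W_{G'}$ has boundedly many eigenvalues of modulus at least $\delta_1$, and the rest of its spectral decomposition has Schatten $6$-norm $O(\delta_1^{1/3})$. Let $B$ be a set of vertices, of small linear size, outside which the corresponding eigenfunctions are bounded. Split the other vertices into boundedly many parts on which these functions are nearly constant, and move very small parts into $B$. Let $\cP$ consist of $B$ and the remaining parts, and delete the edges at $B$. With suitable constants, the resulting graph $G''$ has at least $(1-3\delta)m$ edges, and $U=(W_{G''})_\cP$ is bounded and satisfies
\[
\|W_{G''}-U\|_\square\le\delta,\qquad \|W_{G''}\|_6^6\le\|U\|_6^6+\delta.
\]

There are $e^{O(n)}$ possible pairs $(\cP,U)$. The supergraphs of $G''$ with at most $3\delta m$ more edges have total probability at most $e^{\eps'm}\Pr_p(G'')$. So for one pair $(\cP,U)$, the family $\cF''$ of the corresponding graphs $G''$ has $\Pr_p(\cF'')\ge e^{-(f+3\eps')m}$. Pass to a subsequence along which the proportions of the parts and the values of $U$ converge.

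\medskip\noindent\textbf{Adding penalties.}
Let $\theta$ be a large constant and $p_1=e^\theta p$. For a cell $Q$ of $\cP$, let $W_Q$ be the mean of $W$ on $Q$, and let $u_Q=\max\{U_Q,\theta^{-2}\}$. Define
\[
\Pen(W)=\|W\|_6^6\Big(\int W\Big)^{N-6}+\theta\sum_Q|Q|\frac{W_Q^N}{Nu_Q^{N-1}}.
\]
Let $V$ be the set of pairs in $[n]$. Form $\cH$ from the edge sets of all copies of $K_k$ by independently adding $N$-sets of two kinds: copies of the disjoint union of $C_6$ and $N-6$ edges, and $N$-subsets of a single cell. Choose the probabilities, constant for the first kind and on each cell, so that for bounded $W$ and $x=pW$ the expected sum of $\prod_{v\in e}x_v$ over the added sets is $(\Pen(W)+o(1))m$. All these probabilities are $o(1)$. We record three facts.

First, with probability $1-o(1)$, the degree conditions of Theorem~\ref{thm:JPPS} hold with $\Delta=\Theta(p^{1-N})$. For the cliques this holds because $K_k$ is strictly $2$-balanced. A given set of $i\ge2$ pairs lies in $O(p^{1-N}n^{2-\max\{i,3\}})=o(p^{i-N})$ added sets on average, as $p\gg n^{-1/2}$. Two links share $o(p^{1-N})$ sets on average. Chernoff's inequality gives the required upper bounds, which form a decreasing event.

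Second, with probability $1-e^{-\omega(n^2)}$, the above sum is within $o(m)$ of its mean for all $x\in[0,p_1]^V$. By multilinearity it suffices to check the $2^{|V|}$ extreme points, and Chernoff's inequality applies since $\Theta(n^2p^{1-N})$ sets are added on average.

Third, each graph in $\cF''$ is independent in $\cH$ with probability at least $\exp(-(\Pen(U)+\delta+o(1))m)$.

By Harris's inequality and averaging, some $\cH$ has the first two properties, and its independent sets have $\Pr_{p_1}$-measure at least
\[
\Pr_p(\cF'')\exp\Big[\Big(\theta\int U-e^\theta+1-\Pen(U)-\delta-o(1)\Big)m\Big].
\]
The maximizer in Theorem~\ref{thm:JPPS} satisfies $x\le p_1$. Writing it as $pW$, we obtain
\begin{equation}\label{eq:pen}
F_\beta(W)+\Big(\Pen(W)-\theta\int W\Big)-\Big(\Pen(U)-\theta\int U\Big)\le f+3\eps'+\delta+o(1).
\end{equation}

\medskip\noindent\textbf{Conclusion.}
The function $w^N/(Nu_Q^{N-1})-w$ exceeds its minimum by at least $(w-u_Q)^2/(2u_Q)$, and at $w=U_Q$ it exceeds its minimum by at most $\theta^{-2}$. Hence the cell terms in~\eqref{eq:pen} contribute at least $-1/\theta$, and they force $\|W_\cP-U\|_\infty\to0$ as $\theta\to\infty$. Since $\int U\ge1-3\delta-o(1)$, inequalities~\eqref{eq:clarkson} and~\eqref{eq:pen} give, for large $\theta$ and $n$,
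\[
F_\beta(W)+2^{-6}\|W-W_\cP\|_\square^6\le f+4\eps'.
\]
By the choice of $\eps'$ and $\delta$, the function $W$ is within $\eps/2$ of a minimizer, and $\|W-W_\cP\|_\square<\eps/4$. But some $G\in\cF$ has $\|W_G-U\|_\square\le4\delta$. This $G$ is $\eps$-close to a minimizer, a contradiction.
\end{proof}

\end{document}
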